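# Network Unreliability Without Randomness, in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unreliability of a network is the probability that it disconnects when its edges fail independently. Karger gave a randomized approximation scheme in 1995 and derandomized it for very reliable networks. We give a deterministic polynomial-time approximation scheme for all networks and arbitrary failure probabilities. For every fixed relative error it runs in $m^{1+o(1)}$ time. This matches the randomized algorithm of Cen, Li and Panigrahi, which requires equal failure probabilities. The proof rests on two new facts about percolation on arbitrary finite graphs: the number of components has Poisson-type tails, and the total weight between components is small.

## 1. Introduction

Let $G$ be a connected graph with $n$ vertices and $m$ edges, in which edge $e$ fails independently with probability $p_e$. Its *unreliability* $u$ is the probability that it disconnects. Give edge $e$ the weight $w_e=\ln(1/p_e)$, and let $\lambda$ be the weight of a minimum cut.

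**Previous results.** Provan and Ball [PB83] showed that computing $u$ is #P-hard, and asked about a fixed relative error $\varepsilon$. Karger [K99a] gave a randomized fully polynomial scheme. After improvements including [HS18, K20, CHLP24], Cen, Li and Panigrahi [CLP25] reached randomized time $m^{1+o(1)}\varepsilon^{-O(1)}$ for equal $p_e$. The recent schemes for hypergraphs [Z26] and for two-terminal reliability [FFG26] are also randomized.

Karger [K99a] also gave a deterministic scheme, essentially for $e^{-\lambda}\le n^{-2-\Omega(1)}$. In that range a union bound shows that only near-minimum cuts matter. To our knowledge, no deterministic polynomial-time scheme was known for general networks, even for fixed $\varepsilon$ and equal $p_e$.

**New results.**

**Theorem 1.** Given $G$, arbitrary probabilities $p_e$, and $0<\varepsilon<1/100$, a number in $(1\pm\varepsilon)u$ can be computed deterministically:

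* **(a)** in time $m^{1+o(1)}$, if $\varepsilon\ge\exp(-\log^{c}n)$ for a small absolute constant $c>0$;
* **(b)** in time $m^{O(1)}\cdot(1/\varepsilon)^{(\log\log(1/\varepsilon))^{O(1)}}$, for every $\varepsilon$.

The dependence on $1/\varepsilon$ in (b) is slightly superpolynomial. We do not obtain a *fully* polynomial deterministic scheme.

For the structural result, let $\Pi$ be the random partition of the vertices into components. Put $X=|\Pi|-1$ and $\kappa=\mathbb E X$. Let $z$ be the expected number of failed cuts, and $w(\Pi)$ the total weight of edges between components.

**Theorem 2.** There is an absolute constant $C$ such that every network satisfies the following.

* **(a)** $\Pr[X\ge x]\le(\kappa/x)^{x/20}$ for all integers $x\ge C\kappa$, and $\ln(1+z)=\Theta(\kappa)$. If $u\le1/2$, then $z=\Theta(u)$.
* **(b)** $\mathbb E\,w(\Pi)\le C\kappa\tau\ln^2(\tau+\kappa)$, where $\tau=2+\ln(n/\kappa)$.

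For comparison, Karger's phase transition theorem [K20], used in [CLP25], gives $z\approx u$ once $u\le n^{-C/\log\log n}$. At $u=1/2$, part (b) gives $\mathbb E\,w(\Pi)=O(\log n\,(\log\log n)^2)$, while the complete graph has $\Omega(\log n)$.

**Outline.** The quantity $1-u$ is a signed sum over all vertex partitions. Sections 2, 4 and 5 show that, for fixed $\varepsilon$, we need only the partitions that cut an average tree of a tree packing in $(\log\log n)^{O(1)}$ edges. Section 3 sums over these partitions exactly, without listing them. Section 6 handles unequal probabilities, and Section 7 assembles the algorithm.

**Conventions.** $C$ and $c$ denote large and small constants that may change from line to line. We contract edges with $p_e=0$, delete those with $p_e=1$, and merge parallel input edges. Arithmetic operations, including $\exp$ and $\ln$, have unit cost.

## 2. The number of components

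A *network* is a multigraph with nonnegative weights $w$, in which $e$ fails with probability $e^{-w_e}$. It need not be connected. It is *uniform* if all edges have the same weight $\gamma$. We write $\partial S$ for the edges leaving $S$. For an edge function $b$, let $|b|$ be its total and $b(\mathcal P)$ its sum over the edges crossing a partition $\mathcal P$. Then
$$z(w)=\sum_{\text{cuts}}e^{-w(\partial S)}=\mathbb E[2^X-1],\qquad e^{-\lambda}\le u\le\kappa\le z .$$
Fix a root vertex, so that $X$ counts the non-root components.

Weights add under independent superposition. So for $0\le b\le w$ we may first *reveal* the outcome of $w-b$ and contract the surviving edges. This leaves a random network with weights $b$, whose $\kappa$ is the conditional expectation of $X$. Also,
$$\frac{d}{ds}\kappa(w-sb)=\mathbb E_{w-sb}\,b(\Pi).\tag{1}$$
The right side is nondecreasing in $s$, and $w(\Pi)\ge\lambda X/2$. Hence
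$$\kappa(w-b)\le\kappa(w)+|b|,\qquad s\,\mathbb E_w b(\Pi)\le\kappa(w-sb)-\kappa(w),\qquad \kappa((t+s)w)\le e^{-s\lambda/2}\kappa(tw).\tag{2}$$

We need three more elementary facts. First, a non-root part of a partition contains a non-root component if its boundary fails. By Jensen's inequality,
$$\kappa\ge j\,e^{-2w(\mathcal P)/j}\quad\text{if }|\mathcal P|=j+1.\tag{3}$$

Second, suppose every partition into $j\ge r$ parts has weight at least $\tau j$. Run the weights $tw$ from $t=0$ to $t=1$. While $|\Pi|\ge r$, the quantity $\binom{|\Pi|}{r}$ loses a fraction $r/|\Pi|$ of its value at rate $w(\Pi)\ge\tau|\Pi|$. So
$$\Pr[|\Pi|\ge r]\le\tbinom nr e^{-\tau r}.\tag{4}$$

Third, if $b(\Pi)\ge y>0$, then some failed cut has $b$-value at least $y/2$. A union bound gives
$$\Pr[b(\Pi)\ge y]\le z(w-b)\,e^{-y/2}.\tag{5}$$

**Lemma 3.** Let $0\le b\le w$ and $r=\kappa(w-b)/\kappa(w)$. Then $\kappa(w-sb)\le r^{\sqrt s}\kappa(w)$ for $s\in[0,1]$, and $\mathbb E_w b(\Pi)\le2\kappa(w)\ln^2(er)$.

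*Proof.* Let $x(s)=\ln(\kappa(w-sb)/\kappa(w))$. Under $w-sb$, the expected number of non-root components is $\kappa(w-sb)$. By (1), their expected total $b$-boundary is at most $2x'(s)\kappa(w-sb)$. Adding back $sb$ leaves a component $S$ intact with probability $e^{-sb(\partial S)}$.

Jensen's inequality now gives $\kappa(w)\ge\kappa(w-sb)e^{-2sx'(s)}$, that is, $x\le2sx'$. So $x(s)/\sqrt s$ is nondecreasing, which is the first claim. For the second, use (2) with $s=\ln^{-2}(er)$. ∎

**Lemma 4.** In every network:

* **(a)** $\Pr[X\ge x]\le(\kappa/x)^{x/20}$ for integers $x\ge C\kappa$, and $1-u\le2e^{-c\kappa}$.
* **(b)** $\mathbb EX^2\le C\kappa(1+\kappa)$, and $\mathbb E[q^X;X>0]\le\kappa\exp(q^C(1+\kappa))$ for $q\ge2$.
* **(c)** $\ln(1+z)=\Theta(\kappa)$, and $\kappa\le Cu(1+\kappa)$.

*Proof.* We reveal the edges one at a time, always choosing one of small influence. First split edges into parallel copies so that every $p_e\ge1/2$.

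In a network with $N+1$ vertices, put $D_e=\kappa(G-e)-\kappa(G/e)$. This equals $\Pr[e\text{ crosses }\Pi]/p_e$ and is at most 1. Lemma 3 gives $\sum_e w_eD_e\le4\kappa\ln^2(eN/\kappa)$, and (2) gives $|w|\ge N-\kappa$. So if there is any edge, some edge has $D_e\le C_0(\kappa/N)^{0.98}$. (This is trivial when $\kappa\ge N/2$.)

Reveal such an edge, delete or contract it, discard loops, and repeat. The current value $Y$ of $\kappa$ is a martingale that ends at $X$. Fix $h\ge2\kappa$ and an integer $N_0\ge0$. Stop when $Y\ge h$, or $N\le N_0$, or no edge remains. Until then,
$$D_e\le\delta_N:=\min\{1,C_0(h/N)^{0.98}\}.$$

Suppose $|\theta|\delta_N\le1/3$ for all $N>N_0$. With $a=\theta D_e$ and $p=p_e$, one step multiplies $e^{\theta Y}$ on average by
$$pe^{(1-p)a}+(1-p)e^{-pa}\le1+(1-p)a^2 .$$
An extra factor $e^{-6\theta^2\delta_N^2}$ on the contraction branch brings this average down to at most 1. Each value of $N$ sees at most one contraction. So at the stopping time
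$$\mathbb E\,e^{\theta(Y-\kappa)}\le\exp\Big(6\theta^2\sum_{N>N_0}\delta_N^2\Big).\tag{6}$$

To bound $1-u$ we may assume $\kappa\ge1$. Take $h=2\kappa$ and $N_0=0$, so that $\sum\delta_N^2\le C\kappa$. If $X=0$, then $|Y-\kappa|\ge\kappa$ at the stopping time. Applying (6) with $\theta=\pm c$ gives $1-u\le2e^{-c\kappa}$.

For the upper tail, let $r=x/\kappa$ be large. Take $h=xr^{-1/2}$, $N_0=\lceil xr^{1/16}\rceil$ and $y=h/N_0$. Then $\sum\delta_N^2\le CN_0y^{1.96}$. With $\theta=cy^{-0.96}$, (6) gives
$$\Pr[Y\ge h]\le\exp(-cN_0y^{0.04})\le\exp(-cxr^{0.04}).$$
If we stop with $Y<h$ and no edges, then $X<x$. If we stop with $Y<h$ and $N\le N_0$, then by (3) every partition into $j\ge x+1$ parts has weight at least $\frac j8\ln r$. By (4), the event $X\ge x$ then has conditional probability at most $(2er^{-1/16})^{x+1}$. This proves (a).

By (a), $\Pr[X\ge x]\le\kappa(2q)^{-x}$ for $x\ge40+q^C\kappa$. Splitting the expectations at this point gives (b). Part (c) follows from (b), from $1+z\ge2^\kappa$, and from $u\ge\kappa^2/\mathbb EX^2$. ∎

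This proves Theorem 2(a).

## 3. Exact summation over small partitions

A *hierarchy* for a connected network is a rooted tree whose leaves are the vertices and whose internal nodes have at least two children. We identify a node with its set of leaves. The hierarchy has *quality* $\alpha$ if every $S\subset V$ can be separated from $V\setminus S$ in the tree by deleting the parent edges of some nodes $U$ with $\sum w(\partial U)\le\alpha\,w(\partial S)$.

A tree cut sparsifier gives a hierarchy of the same quality. For polynomially bounded integer weights, the following can be computed deterministically.

* **(H1)** Quality $\log^{O(1)}n$ and depth $O(\log n)$, in polynomial time [Rä02, BKR03, HHR03]. Such hierarchies exist for all weights.
* **(H2)** Quality $\exp(O(\log^{5/6}m\,\log\log m))$, in time $m^{1+o(1)}$ [B+24].

We use hierarchies much as unbreakable tree decompositions are used in [LSS20].

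### Patterns

Fix a connected unweighted multigraph, a hierarchy of quality $\alpha$, spanning trees $T_1,\dots,T_M$, and integers $s,q\ge1$. Put $a=2\lceil\alpha\rceil s$. Contract the parent edge of every internal non-root node with $|\partial U|>a$.

Consider a $q$-colouring of $V$ with at most $s$ bichromatic edges. Its colour classes can all be separated by deleting at most $a$ tree edges, each above a node with $|\partial U|\le a$. None of these edges was contracted. Therefore:

> (∗) At every node, all but at most $a$ children are monochromatic in one common colour. Each exceptional child has at most $a$ boundary edges.

A *port* of a node is one of its vertices that has an edge leaving the node. Every node has at most $a$ ports. Let $\Gamma_U$ be the set of ports of the children of $U$. Call $U$ *big* if it has more than $a^3$ children.

At a big node, a *pattern* is a colouring of $\Gamma_U$ with a designated *ground* colour. A child is *active* if it has a port of another colour. We require that at most $a$ children are active, each with at most $a$ boundary edges. Two children are adjacent if an edge joins them, so the active children fall into connected groups.

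* The pattern is *anchored* if every group contains a port of $U$.
* It is *free* if there is exactly one group, and that group contains no port of $U$.

At a node that is not big, every colouring of $\Gamma_U$ counts as an anchored pattern with all children active.

A *run* of a colouring in a linear order is a maximal monochromatic interval. The *length* of a pattern is its least number of runs over the preorders of $T_1,\dots,T_M$, restricted to $\Gamma_U$. A colouring of $V$ that cuts $j$ edges of $T_i$ has at most $2j+1$ runs in the preorder of $T_i$, and so does any restriction of it.

**Lemma 5.** Let $P=aqM$. At each node there are $P^{O(j)}$ anchored patterns of length at most $j$. The same bound holds for free patterns of length at most $j$ in which a given child is active. Both lists can be generated in time $P^{O(j)}$.

*Proof.* This is immediate unless the node is big. At a big node, guess the tree and the ground colour. There are at most $j$ non-ground runs, each of size at most $a^2$.

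Let the *seeds* be the children containing ports of $U$ in the anchored case, and the given child in the free case. Every group contains a seed. So while some non-ground run is unknown, an unknown one meets a seed, a known active child, or a neighbour of a known active child. This leaves $a^{O(1)}q$ choices for the next run. ∎

### The summation

Put $\mu(\mathcal P)=(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!$ and
$$\rho_e=\frac{1+\#\{i:e\in T_i\}}{M}.$$

**Theorem 6.** Given the hierarchy, the trees and an integer $k\ge1$, one can compute in time $\tilde O(m)\,(\alpha kM)^{O(k)}$ the polynomial
$$\sum_{\mathcal P:\ \rho(\mathcal P)\le k}\mu(\mathcal P)\,x^{\#\text{crossing edges}}\,y^{M\rho(\mathcal P)} .$$

*Proof.* Let $s=Mk$ and work in $\mathbb Z[x,y]/(y^{s+1})$. Give a bichromatic edge $e$ the factor $xy^{M\rho_e}$. It suffices to sum the products of these factors over all $q$-colourings, for each $q\le k+1$. Indeed, $\mathcal P$ is induced by $q(q-1)\cdots(q-|\mathcal P|+1)$ colourings. When $\rho(\mathcal P)\le k$, this polynomial has degree at most $k+1$, and its derivative at $q=0$ is $\mu(\mathcal P)$.

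Call a colouring of $V$ *relevant* if its bichromatic edges have total $\rho$ at most $k$. It then has at most $s$ bichromatic edges and cuts some tree at most $k$ times. All other colourings contribute zero.

Working upwards, we compute a sparse table $Z_U$ indexed by colourings of the ports of $U$. It sums the factors of the edges inside $U$ over *some* set of colourings of $U$ that includes all restrictions of relevant colourings. At the root, any such table gives the answer. For a non-root node, the entry $Z_U(g)$ with all ports coloured $g$ has constant term 1, since the graph is connected. So this entry is invertible.

At a node that is not big, enumerate the patterns of length at most $2k+1$. For each, multiply the children's entries and the factors of the edges between children.

At a big node, do the following for each ground colour $g$. Give a pattern $\sigma$ the weight
$$\mathrm{wt}(\sigma)=(\text{factors of its bichromatic edges between children})\cdot\prod_{i\text{ active}}\frac{Z_i(\sigma)}{Z_i(g)} .$$
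Use only patterns of length at most $2k+1$. Call patterns *compatible* if their active sets are disjoint and non-adjacent. Let $N_\sigma$ consist of the active children of $\sigma$ and their neighbours. For a set $B$ of children, let $\Xi(B)$ be the sum of $\prod\mathrm{wt}(\sigma)$ over compatible sets of free patterns with no active child in $B$. For each anchored $\sigma$, add
$$\mathrm{wt}(\sigma)\,\Xi(N_\sigma)\prod_{\text{children }i} Z_i(g)$$
to the entry of $Z_U$ that $\sigma$ determines.

*Correctness.* By (∗), a relevant colouring splits uniquely into an anchored pattern and compatible free patterns. For any one of these patterns, consider recolouring with $g$ all vertices of the children active in the others. This creates no bichromatic edge, so the pattern has length at most $2k+1$. Thus the colouring is counted. A nonzero term has at most $k$ free patterns, hence at most $(k+1)a\le a^2$ active children. So it determines its ground colour, and nothing is counted twice.

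*Computing $\Xi$.* We use a formal version of the usual polymer recursion (compare [PR17]):
$$\frac{\Xi(B)}{\Xi(B\cup\{i\})}=1+\sum_{\sigma}\mathrm{wt}(\sigma)\,\frac{\Xi(B\cup N_\sigma)}{\Xi(B\cup\{i\})}.$$
The sum is over free patterns in which $i$ is active and no member of $B$ is. The last ratio is a product of $a^{O(1)}$ inverses of ratios of the kind on the left.

Let $\sigma$ be free of length $j$. Each monomial in the numerator of $\mathrm{wt}(\sigma)$ comes from a nonconstant colouring of $V$ that equals $g$ outside the active children. This colouring cuts every tree at least $\max\{1,(j-1)/2\}\ge j/3$ times. So every monomial of $\mathrm{wt}(\sigma)$ has $y$-degree at least $Mj/3$.

To compute a ratio up to $y$-degree $Mk'$, we therefore make $P^{O(j)}$ recursive calls with parameter $k'-j/3$, for each $j\le3k'$. One ratio costs $P^{O(k)}$ in total. Telescoping gives $\Xi(\emptyset)$ with one ratio per child, and each $\Xi(N_\sigma)$ with $a^{O(1)}$ more. The hierarchy has $O(n)$ nodes, and all integers have $\tilde O(s)$ bits. ∎

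## 4. Failed cuts are light

The main step is Lemma 8. It shows that every bond of moderate weight contains a light edge set from a family whose total failure probability is not much more than $z$.

For $D\subsetneq V$ let $z_D=\sum_{\emptyset\ne A\subseteq D}e^{-w(\partial A)}$, so $z_D\le z$. Fix a $0/1$ colouring outside $D$ and an edge set $E'$ containing all edges that meet $D$. For $A\subseteq D$, colour $A$ with 1 and $D\setminus A$ with 0. Let $F(A)$ be the set of bichromatic edges in $E'$, and put $f(A)=e^{-w(F(A))}$.

**Lemma 7.** If $z\le1$ and $\eta\le1/2$, then
$$\sum_{A:\ f(A)\le\eta}f(A)\le C\ln(1/\eta)\,z_D+3n\eta .$$

*Proof.* We use Griffiths' positivity argument. Any factor $e^{-t\mathbf 1[\chi_v\ne\chi_{v'}]}$ with $t\ge0$ equals $a+b(-1)^{\chi_v+\chi_{v'}}$ for some $a,b\ge0$. Expand a product of such factors and sum over the colours of the unfixed vertices. Every term is largest when all fixed vertices have colour 0. In particular, $\sum_Af(A)\le1+z_D\le2$.

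Now let $A_0\subseteq A_1\subseteq D$ and $D'=A_1\setminus A_0$. We claim that
$$\sum_{\substack{A_0\subseteq A,A'\subseteq A_1\\ A,A'\text{ incomparable}}}f(A)f(A')\le z_{D'}^2.\tag{7}$$
Drop the factors of edges that miss $D'$, and fix the nonempty sets $A\setminus A'$ and $A'\setminus A$. The factors of edges meeting these two sets do not depend on any other colour. Every remaining edge contributes $e^{-2w_e}$ if it is bichromatic, and 1 otherwise. So colouring everything outside $D'$ with 0 can only increase the sum. The sum then runs over pairs of nonempty subsets of $D'$, which proves (7).

We next split the family $\{A:f(A)\le\eta\}$ recursively. Suppose the current subfamily lies between $A_0$ and $A_1$ and has $f$-mass $\phi$. Stop if $\phi\le\max\{3z_{D'},\eta\}$.

Otherwise sort the subfamily by cardinality. The members with mass at most $2\phi/3$ on each side of them have total mass at least $\phi/3$. By (7), one of them, the *pivot*, is incomparable with mass at most $3z_{D'}^2/\phi\le z_{D'}$. Discard this mass and the pivot. Recurse on the proper subsets of the pivot and on its proper supersets.

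The recursion has depth $O(\ln(1/\eta))$. At each depth the sets $D'$ are disjoint, so their values $z_{D'}$ sum to at most $z_D$. The pivots form a chain, so there are at most $n$ pivots and $n+1$ stopped subfamilies. Adding up the masses proves the lemma. ∎

A *bond* is a cut with both sides connected. In the next two lemmas, constants may depend on $K\ge1$.

**Lemma 8.** Suppose a uniform network has $\lambda\ge2$, $n\le e^{K\lambda}$, $2\le\lambda/\gamma\le\lambda^K$ and $z\le1$. Put $\Delta=(4K+2)\lambda$. There is a family $\mathcal F$ of nonempty edge sets, each of weight at most $\Delta$, such that:

* every bond of weight at most $4\Delta$ contains a member of $\mathcal F$;
* $\sum_{F\in\mathcal F}e^{-w(F)}\le\lambda^Cz$.

*Proof.* Put all bonds of weight at most $\Delta$ into $\mathcal F$. They contribute at most $z$.

For the other bonds, use the patterns of Section 3 with $q=2$, $s=\lceil4\Delta/\gamma\rceil$, a hierarchy from (H1), and $\lfloor\lambda/2\gamma\rfloor$ edge-disjoint spanning trees (Nash-Williams, Tutte). Then $P=\lambda^{O(1)}$, and each bond in question cuts some tree $O(1)$ times.

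Given such a bond, take a lowest node $U$ such that the bond's edges inside $U$ weigh more than $\Delta$. The bond induces a pattern of length $O(1)$ at $U$.

If $U$ is big, let $S$ be the side that does not have the ground colour. It is connected. If it met an inactive child, it would lie inside that child and avoid its ports. The whole bond would then lie inside the child, contrary to the choice of $U$. So $S\cap U$ lies in the active children. Connectivity of $S$ now makes the pattern anchored or free.

For each anchored or free pattern of this length with at most $s$ bichromatic edges, list its *pieces* in a fixed order. The pieces are the edge sets inside the active children, and the individual bichromatic edges between children. Our bond has weight at most $\Delta$ in each piece and more than $\Delta$ in total. So its weight in some interval of the list lies in $[\Delta/2,\Delta]$: take a single heavy piece, or else a shortest heavy prefix.

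Call a pattern together with an interval a *window*. Let $E'$ be the union of the pieces in the interval, and $D$ the set of non-port vertices of the children in it. The pattern colours all other endpoints of $E'$, so Lemma 7 applies. For every window, add to $\mathcal F$ all sets $F(A)$ whose weight lies in $[\Delta/2,\Delta]$. Now every required bond is covered.

By Lemma 5 there are at most $n\lambda^C$ windows. The hierarchy has depth $O(\lambda)$, so each vertex lies in $D$ for at most $\lambda^C$ windows. Hence $\sum z_D\le2\lambda^Cz$. Lemma 7 with $\eta=e^{-\Delta/2}$ bounds the total by $\lambda^C(z+n^2e^{-\Delta/2})$. Finally, $n^2e^{-\Delta/2}\le e^{-\lambda}\le z$. ∎

**Lemma 9.** If a network has $\lambda\ge2$ and $n\le e^{K\lambda}$, then $\mathbb E\,w(\Pi)\le C\kappa\lambda\ln^2(\lambda+\kappa)$.

*Proof.* We first show that a network as in Lemma 8 satisfies
$$\kappa(tw)\le\lambda^Ce^{(1-t)\Delta}z(w)\qquad(0\le t\le1).\tag{8}$$
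It suffices to check this where $e^{t\Delta}\kappa(tw)$ is largest. At $t=0$ it follows from $n\le e^{\Delta-\lambda}$, and at $t=1$ from $\kappa\le z$.

At an interior maximum, (1) gives $\mathbb E_{tw}w(\Pi)=\Delta\kappa(tw)$. So on average at least $\kappa(tw)/2$ non-root components have $w$-boundary at most $4\Delta$. Each such boundary contains a bond, and hence a failed member of $\mathcal F$. A member lies in at most two boundaries. Thus
$$\kappa(tw)\le4\sum_{F\in\mathcal F}e^{-tw(F)}\le4\lambda^Ce^{(1-t)\Delta}z(w),$$
which proves (8).

Now let $w$ be any network satisfying the hypothesis of the lemma. Put $t_1=1+C\ln(2+\kappa)/\lambda$, which is $O(1)$ because $\kappa\le n$. By (2) and Lemma 4, $z(t_1w)\le\min\{1,C\kappa\}$.

Karger's sampling theorem [K99b] gives a uniform network $w'$ in which every cut has between $1$ and $1+1/\lambda$ times its weight in $t_1w$, and a minimum cut has $\Theta(\lambda^2\log n)$ edges. So (8) applies to $w'$, with a larger $K$.

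Let $t=(1-1/\lambda)/(t_1(1+1/\lambda))$. No cut is heavier in $tw'$ than in $(1-1/\lambda)w$. Since $\kappa=\Theta(\ln(1+z))$ in every network, and $z$ depends only on cut weights,
$$\kappa((1-1/\lambda)w)\le C\kappa(tw')\le(\lambda+\kappa)^C\kappa .$$
Apply Lemma 3 with $b=w/\lambda$. ∎

We now remove the connectivity assumption. The case $b=w$ of the next theorem is Theorem 2(b).

**Theorem 10.** Let $0\le b\le w$, $\kappa=\kappa(w)$ and $\tau\ge2$. If $\kappa(w-b)\le e^\tau\kappa$, then $\mathbb E_wb(\Pi)\le C\kappa\tau\ln^2(\tau+\kappa)$.

*Proof.* First consider any network on $N+1$ vertices and any $\tau\ge2$. Repeatedly split it along cuts of weight less than $\tau$, until each part is a single vertex or induces minimum cut at least $\tau$. Call the edges inside parts *$\tau$-strong*. If there are $j+1$ parts, the other edges weigh at most $\tau j$. By (3), this is at most $\tau e^{2\tau}$ times the network's $\kappa$. We claim that
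$$\mathbb E[\text{weight of strong edges crossing }\Pi]\le C\tau\,\mathbb E[X\ln^2(\tau+X)]+2N^2e^{-13\tau}.\tag{9}$$

If $N\ge e^{13\tau}$, this follows from $\mathbb E\,w(\Pi)\le N$, a case of (2). Otherwise reveal the edges that are not strong. Each nontrivial connected piece of the remaining network has minimum cut $\lambda'\ge\tau$. If $\lambda'\le52\tau$, apply Lemma 9 to the piece. If not, (2) bounds its contribution by $2(n'-1)e^{-13\tau}$, where $n'$ is its number of vertices. Summing over pieces and using the convexity of $x\ln^2(\tau+x)$ proves (9).

Return to the given $w,b,\tau$. Reveal $w-b$ to obtain a network $G_0$ with weights $b$. Put $\tau_i=2^{-i}\tau$. While $\tau_i\ge2+\ln(1+\kappa)$, reveal the $\tau_i$-strong edges of $G_i$ to obtain $G_{i+1}$. Let $G_i$ have $N_i+1$ vertices.

Given $G_i$, the number $N_{i+1}$ is the variable $X$ of the network of strong edges. By (2), its mean is at most $e^{3\tau_i}\kappa(G_i)$. Likewise, $N_0$ is the variable $X$ of $w-b$. Lemma 4(b) and $\mathbb E\,\kappa(G_i)^2\le\mathbb EX^2$ give
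$$\mathbb EN_i\le e^{6\tau_i}\kappa,\qquad \mathbb EN_i^2\le Ce^{12\tau_i}\kappa(1+\kappa).$$
Lemma 4(b) also gives $\mathbb E[X\ln^2(\tau+X)]\le C\kappa\ln^2(\tau+\kappa)$. So by (9), the edges revealed in round $i$ contribute at most $C\kappa\tau_i\ln^2(\tau+\kappa)$. These bounds sum geometrically.

For the last network $G_I$, use Lemma 3 and the concavity of $\ln^2(er)$ on $r\ge1$. Its edges contribute at most $2\kappa\ln^2(e\,\mathbb EN_I/\kappa)\le C\kappa\ln^2(2+\kappa)$. ∎

## 5. Uniform networks

In this section and the next, we are given $L\ge\ln(1/\varepsilon)$ and $\Lambda\ge2+\ln n$, with the promise
$$\kappa\le L,\qquad\lambda\le\Lambda .$$
Put $k=\lceil L\ln^{C}(L\Lambda)\rceil$ for a sufficiently large $C$.

As in [CLP25], we use Thorup's ideal loads $\ell^*$. In a connected uniform network they have the following properties ([T07]; see also [CLP25, §3.1]).

* **(T1)** $\ell^*_e\le2\gamma/\lambda$. For each $x>0$, the edges with $\ell_e^*>x$ are the crossing edges of a partition $\mathcal P$, and their total load is $|\mathcal P|-1$.
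* **(T2)** Choose $M\ge6(\lambda/\gamma)\delta^{-2}\ln m$ trees, where $\delta\le1$, each a minimum spanning tree for the usage counts of the earlier ones. The fraction of them containing $e$ is within $\delta\gamma/\lambda$ of $\ell_e^*$.

Write $\mathcal P\ge\Pi$ if $\mathcal P$ is a coarsening of $\Pi$. This event has probability $e^{-w(\mathcal P)}$. Also $\sum_{\mathcal P\ge\Pi}\mu(\mathcal P)=\mathbf 1[X=0]$. Hence
$$1-u(w)=\sum_{\mathcal P}\mu(\mathcal P)e^{-w(\mathcal P)}.\tag{10}$$

Apply (10) to the contracted graph $G/\Pi$, and classify its connected subgraphs by their lexicographically first spanning tree. This gives Penrose's identity [Pe67]:
$$\sum_{\mathcal P\ge\Pi}\mu(\mathcal P)e^{-v(\mathcal P)}=\sum_{T}\prod_{e\in T}(1-e^{-v_e})\prod_{e\in A_T}e^{-v_e}.\tag{11}$$
Here $T$ ranges over spanning trees of $G/\Pi$, and $A_T$ is a set of other edges of $G/\Pi$. Both sides are analytic, so (11) holds for all complex $v$.

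**Proposition 11.** For a connected uniform network with $\gamma\le1$ and a hierarchy of quality $\alpha$, we can compute $(1\pm\varepsilon)u$ in time $\tilde O(m)(\alpha L\Lambda/\gamma)^{O(k)}$.

*Proof.* Pack $M=\lceil6(\Lambda/\gamma)^2\ln(2m)\rceil$ trees as in (T2), and define $\rho$ as in Section 3. Put
$$t=48\ln k,\qquad J=\lfloor tk/8\rfloor,\qquad \psi(x)=e^{-tx}\sum_{j\le J}\frac{(tx)^j}{j!}.$$
Using Theorem 6, output
$$\hat u=1-\sum_{\rho(\mathcal P)\le k}\mu(\mathcal P)\,\psi(\rho(\mathcal P))\,e^{-w(\mathcal P)} .$$

*Step 1: $\rho(\Pi)$ has an exponential moment.* Let $\tau_e=\min\{\gamma/\ell_e^*,\Lambda\}$. Then $\tau_e\ge\lambda/2$ and $\rho_e\le3\gamma/\tau_e$. By (T1) and (3), for $\tau\le\Lambda$ the edges with $\tau_e<\tau$ have load at most $e^{2\tau}\kappa$ and weight at most $\tau e^{2\tau}\kappa$.

Put $b_e=\gamma/\tau_e$ if $\tau_e\ge1$, and $b_e=0$ otherwise. Then $b\le w$ and $\rho(\Pi)\le3b(\Pi)+3e^2\kappa$.

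Let $w'=w-\beta b$ with $0\le\beta\le1/2$. For $\tau=1,2,4,\dots$, let $b_\tau$ equal $w/2$ on the edges with $\tau\le\tau_e<2\tau$, and 0 elsewhere. If $b_\tau\neq0$, then $\kappa(w'-b_\tau)\le e^{6\tau}\kappa(w')$. For $2\tau\le\Lambda$ this follows from (2) and the weight bound above. Otherwise it follows from $n\le e^{2\tau}$ and $\kappa\ge e^{-\lambda}\ge e^{-4\tau}$.

Since $b\le\sum_\tau2b_\tau/\tau$, Theorem 10 gives
$$\mathbb E_{w'}b(\Pi)\le C\kappa(w')\ln^3(\Lambda+\kappa(w')).$$
By (1), it follows that $\kappa(w-\beta b)\le2\kappa$ for $\beta=c/\ln^3(L\Lambda)$. Put $\theta=\beta/48$. Then (5) and Lemma 4 give
$$\mathbb E[e^{4\theta\rho(\Pi)};X>0]\le u\,e^{CL}.\tag{12}$$

*Step 2: the error for a fixed $\Pi$.* We have $1-\hat u=\mathbb E\,g(\Pi)$, where
$$g(\Pi)=\sum_{\mathcal P\ge\Pi,\ \rho(\mathcal P)\le k}\mu(\mathcal P)\psi(\rho(\mathcal P)).$$
If $X=0$, then $g=1$. So fix $\Pi$ with $X\ge1$.

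First omit the condition $\rho(\mathcal P)\le k$. We use Taylor interpolation, in the spirit of Barvinok [Ba16]. Let $\phi(\zeta)$ be the sum (11) with $v=\zeta\rho$, so $\phi(0)=0$. For $\operatorname{Re}\zeta\ge-\theta$ and $|\zeta|\le3t$, (11) gives
$$|\phi(\zeta)|\le e^{\theta\rho(\Pi)}\frac{(3t\rho(\Pi))^X}{X!}\le e^{2\theta\rho(\Pi)}(3t/\theta)^X.$$
The unrestricted sum is the degree-$J$ Taylor polynomial of $y\mapsto\phi(t(1-y))$ about 0, evaluated at $y=1$. By Cauchy's estimate on $|y|=1+\theta/t$, its absolute value is at most $(t/\theta)e^{-\theta k/20}$ times the bound above.

To restore the condition, we use the following bound for integers $i\ge1$:
$$\sum_{\mathcal P\ge\Pi,\ \rho(\mathcal P)\le i}|\mu(\mathcal P)|\le2(X+1)^{4i+1}.\tag{13}$$
Indeed, each such $\mathcal P$ cuts at least half of the trees at most $2i$ times. For one tree, fix a spanning tree of its image in $G/\Pi$. There are at most $(X+1)^{2i}$ choices for the cut edges. They leave $r\le\min\{2i,X\}+1$ pieces, whose partitions have total $|\mu|$ at most $r^r$.

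Suppose $X+1\le k^3=e^{t/16}$. Then (13) and $\psi(x)\le2^Je^{-tx/2}$ bound the terms with $\rho(\mathcal P)>k$ by $e^{-k}$ in total. If instead $X+1>k^3$, then (13) directly gives $|g|\le e^{X-k}$. In both cases
$$|g(\Pi)|\le e^{-\theta k/20}\,e^{2\theta\rho(\Pi)}\,(3t/\theta)^{2X}.$$

*Step 3: averaging.* By Cauchy–Schwarz, (12) and Lemma 4,
$$|\hat u-u|\le u\exp\big(L(t/\theta)^C-\theta k/20\big).$$
By the choice of $k$, this is at most $\varepsilon u$. ∎

## 6. Arbitrary weights

We round the weights so that light partitions are preserved, and add a light path that protects the other partitions. A similar overlay appears in Li's deterministic minimum cut algorithm [Li21].

**Lemma 12.** Let $W\ge1$, and suppose all weights are at most $W$.

* **(a)** Suppose $\kappa\le W$ or $\lambda\ge1$. One hierarchy computation gives an order of $V$ in which every partition of weight at most $3W$ has $O(\alpha W)$ runs.
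* **(b)** Fix an order, integers $B,R\ge1$, a number $\delta\in(0,1)$, and $\gamma\le c\delta^2/(B^2\ln^3(2nR))$. In time $\tilde O(mR)$ we can find roundings $w_1,\dots,w_R$ of $w$ to multiples of $\gamma$, with mean $\bar w$, such that every partition with at most $B$ runs satisfies
$$|(w_i-w)(\mathcal P)|\le\delta(w(\mathcal P)+1),\qquad|(\bar w-w)(\mathcal P)|\le\delta R^{-1/2}(w(\mathcal P)+1).$$

*Proof.* (a) Build a hierarchy for the weights $\lceil mw_e\rceil/m$, and list its leaves in depth-first order. The parts of the partition are separated by deleting the parent edges of nodes of total boundary at most $8\alpha W$. Each deletion adds at most two runs.

It remains to bound the number $r$ of non-root nodes with boundary less than 1. If $\lambda\ge1$, there are none. Otherwise these laminar sets divide $V$ into $j+1$ atoms, with $j\ge r/2$ and crossing weight at most $r$. By (3), $r\le2e^4\kappa$.

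(b) View the edges as points of $[n]^2$. The crossing edges of $\mathcal P$ are those in a disjoint union of at most $D=O(B^2\log^2n)$ dyadic rectangles.

Round every weight up or down independently and without bias. For a rectangle $Q$ and $0<h\le1$,
$$\mathbb E\exp\big(\pm h(w_i-w)(Q)/\gamma\big)\le\exp(h^2w(Q)/\gamma).$$
Taking $h=\delta$, the error exceeds $\delta(w(Q)+1/D)$ with probability at most $2e^{-\delta^2/(\gamma D)}$. Taking $h=\delta R^{-1/2}$ gives the same probability for $\bar w$, with the smaller error.

These exponential bounds sum to less than 1 over all nonempty rectangles and all $i$. Fix the roundings by conditional expectations of the exponentials [Ra88]. Each choice affects $O(\log^2n)$ terms. ∎

**Proposition 13.** Under the promise of Section 5, we can compute $(1\pm O(\varepsilon))u$ for any connected network. The cost is $\tilde O(m)(\alpha L\Lambda)^{O(k)}$ time and $L^{O(L)}$ hierarchy computations on weighted graphs with $O(m)$ edges.

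*Proof.* A single rounding to precision $\varepsilon$ would put $1/\varepsilon$ into the base of the running time. We instead extrapolate from coarse roundings.

*The roundings.* Let $J=\lceil\log_2(1/\varepsilon)\rceil$, let $\eta$ be a small constant, and let $W=(L\Lambda)^C$. Cap all weights at $W$. This changes $u$ and $\kappa$ by at most $me^{-W}\le\varepsilon u$, so the promise survives after increasing $L$ by 1.

Take the order from Lemma 12(a), with run bound $B_0=O(\alpha W)$. Let $\pi$ be the unit-weight path through this order, and put $\omega=1/\lceil2B_0/\eta\rceil$. Apply Lemma 12(b) with $B=\lceil2WJ/\omega\rceil+1$ and $\delta=\eta/(8W)$. Take $R\ge\varepsilon^{-2}$ to be the next power of two, and choose $\gamma$ dividing $\omega$.

For $1\le d\le J$ and $\mathbf i\in[R]^d$, put
$$w_{\mathbf i}=\tfrac1d\big(\omega\pi+w_{i_1}+\dots+w_{i_d}\big),\qquad \xi=w_{\mathbf i}-w,\qquad w^t=w+t\xi\quad(0\le t\le1).$$
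Call $\mathcal P$ *light* if $w(\mathcal P)\le3W$. Then $|\xi(\mathcal P)|\le\eta$, and all coarsenings of $\mathcal P$ are light.

*Only light partitions matter.* If $w^t(\mathcal P)\le W$, then $\mathcal P$ is light. For $t\le1/2$ this is immediate. For $t\ge1/2$ the path forces $\mathcal P$ to have at most $B$ runs, so Lemma 12(b) applies.

Suppose $\kappa(w^t)\le L+1$, and let $s=\ln^{-2}(en)$. Lemma 3 gives $\kappa((1-s)w^t)\le e(L+1)$. By (5) and Lemma 4, under $w^t$ the partition $\Pi$ is light except with probability $\exp(CL-sW/2)$.

We have $|\xi(\mathcal P)|\le(nW)^3$ for every $\mathcal P$, and $u(w)\ge e^{-\Lambda}$. So if the exponent in $W$ is large enough, non-light $\Pi$ contribute at most $\eta^Ju(w)$ to each expectation below. In particular, $|\frac d{dt}\kappa(w^t)|=|\mathbb E\,\xi(\Pi)|<1$. By continuity, $\kappa(w^t)\le L+1$ holds for all $t\in[0,1]$.

*Taylor expansion.* By (10), for $1\le j\le J$,
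$$\frac{d^j}{dt^j}u(w^t)=-\mathbb E_{w^t}\sum_{\mathcal P\ge\Pi}\mu(\mathcal P)(-\xi(\mathcal P))^j .$$
By (11), the inner sum vanishes unless $1\le X\le j$. In that case $\sum|\mu|\le(j+1)^{j+1}\le C^jj!$. The case $j=1$ gives $u(w^t)\le2u(w)$. Taylor's theorem then gives
$$u(w_{\mathbf i})=u(w)-\sum_{j=1}^{J-1}\frac1{j!}\,\mathbb E_w\Big[\sum_{\mathcal P\ge\Pi}\mu(\mathcal P)(-\xi(\mathcal P))^j;\ \Pi\text{ light},\ 1\le X\le j\Big]\pm(C\eta)^Ju(w).\tag{14}$$

*Extrapolation.* For uniform $\mathbf i\in[R]^d$, the mean of $\xi(\mathcal P)^j$ is a polynomial in $1/d$ of degree at most $j$. Its constant term is $((\bar w-w)(\mathcal P))^j$. For light $\mathcal P$ this has absolute value at most $(\varepsilon\eta)^j$.

Lagrange interpolation extracts the constant term using the coefficients
$$a_d=(-1)^{J-d}\binom Jd\frac{d^J}{J!},\qquad\sum_{d=1}^J a_d=1,\qquad\sum_{d=1}^J|a_d|\le(2e)^J.$$
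So for small enough $\eta$, (14) gives $\sum_da_d\,\mathbb E_{\mathbf i}\,u(w_{\mathbf i})=(1\pm O(\varepsilon))u(w)$.

*Few tuples suffice.* For light $\mathcal P$, the power $\xi(\mathcal P)^j$ is a convex combination of products $\prod_{r\le d}f_r(i_r)$ with $|f_r|\le1$. Such products are in turn convex combinations of $\pm1$-valued read-once branching programs of width two. The generator of Impagliazzo, Nisan and Wigderson [INW94] preserves their means within $\varepsilon'$, using $R(d/\varepsilon')^{O(\log d)}$ tuples. Taking $\varepsilon'=\varepsilon C^{-J}$ keeps the error at $O(\varepsilon)u(w)$ and uses $L^{O(L)}$ tuples.

Each $w_{\mathbf i}$ is a connected uniform network with edge weight $\gamma/d$ and $m(\alpha L\Lambda)^{O(1)}$ edges, joining $O(m)$ vertex pairs. It has $\kappa\le L+1$ and $\lambda\le\Lambda+1$. Evaluate it by Proposition 11 with relative error $\varepsilon(2e)^{-J}$, increasing $L$ by a constant factor. ∎

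## 7. Proof of Theorem 1

It suffices to achieve error $O(\varepsilon)$. We may assume $\varepsilon\ge2^{-n}$, since $u$ can be computed exactly in time $2^{O(n)}$ by recursion over vertex subsets.

Compute $\hat\lambda\in[\lambda,3\lambda]$ by Matula's deterministic near-linear time algorithm [M93, K94]. For (a), use (H2) and $\Lambda=C\varepsilon^{-1}\ln(n/\varepsilon)$. For (b), use (H1) and $\Lambda=C\ln(n/\varepsilon)$. In both settings, all weights passed to the hierarchy algorithm are polynomially bounded integers after scaling.

### Case 1: $\hat\lambda\le\Lambda$

We must remove the promise on $\kappa$. If $\hat\lambda\le\varepsilon$, output 1. Otherwise start at $t=\max\{1,6\ln n/\hat\lambda\}$, where $\kappa(tw)\le1$ by (2). Repeat the following steps with $L=C\ln(1/\varepsilon)$.

1. Estimate $u(tw)$ within relative error $\varepsilon$ by Proposition 13.
2. If $t=1$, output the estimate.
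3. If the estimate is at least $1-2\varepsilon$, output 1. This is accurate because $u(w)\ge u(tw)$.
4. Otherwise replace $t$ by $\max\{1,(1-\ln^{-2}(en))t\}$.

When we reach step 4, we know $1-u(tw)\ge\varepsilon$. So $\kappa(tw)=O(\ln(1/\varepsilon))$ by Lemma 4. By Lemma 3, the promise holds for the next $t$. There are $O(\log^3(n/\varepsilon))$ rounds.

In (a), $k=(\log(1/\varepsilon)+\log\log n)^{O(1)}$. This is $O(\log^{1/12}n)$ if $c$ is small enough. Hence $(\alpha L\Lambda)^{O(k)}=n^{o(1)}$.

In (b), $(\alpha L\Lambda)^{O(k)}=(1/\varepsilon)^{(\log\log(n/\varepsilon))^{O(1)}}$. If $\ln(1/\varepsilon)\le\sqrt{\ln n}$, this is $n^{o(1)}$. Otherwise $\log\log(n/\varepsilon)=O(\log\log(1/\varepsilon))$. Either way the stated bound follows.

### Case 2: $\hat\lambda>\Lambda$

By (4),
$$0\le z-u\le\sum_{r\ge3}(2ne^{-\lambda/2})^r\le\varepsilon u,$$
so it suffices to estimate $z$. For $t_0=2\ln n/\lambda$, (2) and Lemma 4 give $z(t_0w)\le C$. So for $\delta\le1$, the cuts heavier than $(1+\delta)\lambda$ contribute at most $Cn^4e^{-\delta\lambda}u$ to $z$.

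For (b), take $\delta=1$. There are $O(n^4)$ remaining cuts, and they can be listed deterministically in polynomial time [K99a, VY92].

For (a), take $\delta=\varepsilon$ and call the remaining cuts *near-minimum*. We sum over them using a tree packing, as in minimum cut algorithms [K00, BLS20].

*The trees.* Scale the weights by $3/\hat\lambda$, so that the minimum cut lies in $[1,3]$, and cap them at 10. Lemma 12(a) gives an order in which near-minimum cuts have at most $B_0=O(\alpha)$ runs. Put $\omega=1/\lceil B_0/\varepsilon\rceil$. Round by Lemma 12(b) with $B=3/\omega+1$, $\delta=\varepsilon$ and $R=1$, and add the path $\omega\pi$.

Cuts with more than $B$ runs now weigh at least 3. The other cuts lose at most a $2\varepsilon$ fraction of their weight. Near-minimum cuts gain at most an $O(\varepsilon)$ fraction. By (T1) and (T2), greedy packing gives $M=n^{o(1)}$ trees that each near-minimum cut crosses at most $2+O(\varepsilon)$ times on average.

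*The estimate.* Let $z_i$ be the sum of $e^{-w(\partial S)}$, in the original weights, over the cuts that cross $T_i$ exactly twice or cross some tree exactly once. A near-minimum cut that crosses no tree exactly once crosses all but an $O(\varepsilon)$ fraction of the trees exactly twice. Hence
$$(1-O(\varepsilon))z\le\max_iz_i\le z,$$
and we output $\max_iz_i$.

*Computing $z_i$.* At most $Mn$ cuts cross some tree exactly once. Subtree sums give their weights and their crossing numbers with every tree, in time $\tilde O(mM^2)$. The crossing numbers also identify all duplicates.

The cuts crossing $T_i$ twice correspond to pairs of tree edges. A graph edge crosses such a cut exactly when its tree path contains one edge of the pair. In a heavy-path numbering, this path consists of $O(\log n)$ intervals. So the pairs affected by a graph edge form $O(\log^2n)$ disjoint rectangles. Sweep over the first tree edge, keeping a segment tree on the second that supports range multiplication and range sums. This computes the sum over all pairs in time $\tilde O(m)$ per tree.

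The total time is $m^{1+o(1)}$, which completes the proof of Theorem 1. ∎

## References

* [Ba16] A. Barvinok. *Combinatorics and Complexity of Partition Functions.* Springer, 2016.
* [B+24] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg, S. Sachdeva. Almost-linear time algorithms for decremental graphs. arXiv:2407.10830.
* [BKR03] M. Bienkowski, M. Korzeniowski, H. Räcke. A practical algorithm for constructing oblivious routing schemes. SPAA 2003.
* [BLS20] N. Bhardwaj, A. M. Lovett, B. Sandlund. A simple algorithm for minimum cuts in near-linear time. SWAT 2020.
* [CHLP24] R. Cen, W. He, J. Li, D. Panigrahi. Beyond the quadratic time barrier for network unreliability. SODA 2024.
* [CLP25] R. Cen, J. Li, D. Panigrahi. Network unreliability in almost-linear time. arXiv:2503.23526.
* [FFG26] W. Feng, Y. Fu, H. Guo. Approximating two-terminal network reliability. arXiv:2608.02523.
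* [HHR03] C. Harrelson, K. Hildrum, S. Rao. A polynomial-time tree decomposition to minimize congestion. SPAA 2003.
* [HS18] D. Harris, A. Srinivasan. Improved bounds and algorithms for graph cuts and network reliability. *Random Struct. Algorithms*, 2018.
* [INW94] R. Impagliazzo, N. Nisan, A. Wigderson. Pseudorandomness for network algorithms. STOC 1994.
* [K94] D. Karger. *Random Sampling in Graph Optimization Problems.* PhD thesis, Stanford.
* [K99a] D. Karger. A randomized fully polynomial time approximation scheme for the all-terminal network reliability problem. STOC 1995; *SIAM J. Comput.*, 1999.
* [K99b] D. Karger. Random sampling in cut, flow, and network design problems. *Math. Oper. Res.*, 1999.
* [K00] D. Karger. Minimum cuts in near-linear time. *J. ACM*, 2000.
* [K20] D. Karger. A phase transition and a quadratic time unbiased estimator for network reliability. STOC 2020.
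* [Li21] J. Li. Deterministic mincut in almost-linear time. STOC 2021.
* [LSS20] D. Lokshtanov, S. Saurabh, V. Surianarayanan. A parameterized approximation scheme for min $k$-cut. FOCS 2020.
* [M93] D. Matula. A linear time $2+\varepsilon$ approximation algorithm for edge connectivity. SODA 1993.
* [PB83] J. S. Provan, M. Ball. The complexity of counting cuts and of computing the probability that a graph is connected. *SIAM J. Comput.*, 1983.
* [Pe67] O. Penrose. Convergence of fugacity expansions for classical systems. In *Statistical Mechanics: Foundations and Applications*, 1967.
* [PR17] V. Patel, G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. *SIAM J. Comput.*, 2017.
* [Rä02] H. Räcke. Minimizing congestion in general networks. FOCS 2002.
* [Ra88] P. Raghavan. Probabilistic construction of deterministic algorithms. *J. Comput. Syst. Sci.*, 1988.
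* [T07] M. Thorup. Fully-dynamic min-cut. STOC 2001; *Combinatorica*, 2007.
* [VY92] V. Vazirani, M. Yannakakis. Suboptimal cuts: their enumeration, weight and number. ICALP 1992.
* [Z26] Z. Zheng. A fully polynomial randomized approximation scheme for hypergraph unreliability. arXiv:2610.41714.
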